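# Every Reed–Solomon code decodes random errors up to capacity in quasi-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed ε > 0 we give a deterministic, quasi-linear time algorithm that decodes any [n,k] Reed–Solomon code from t adversarial errors and e random errors whenever 2t + e ≤ n − k − εn. The field 𝔽_q, the evaluation points and the error positions are arbitrary, and the failure probability is q^{−Ω(n)}. The trade-off is optimal up to εn. Previous decoders reaching capacity need large characteristic or evaluation points in a subfield. Our result also covers full-length codes over binary fields, for which worst-case lists can be superpolynomial just beyond the Johnson radius. The proof rests on a rigidity property of interpolation modules. The same property shows that Rosenkilde's Power decoder attains its conjectured radius, up to an additive constant, for all parameters and in every characteristic.

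## 1. Introduction

Let $\mathbb F=\mathbb F_q$, let $\alpha_1,\dots,\alpha_n\in\mathbb F$ be distinct, and let $1\le k\le n$. The Reed–Solomon (RS) code encodes $f\in\mathbb F[X]$ of degree less than $k$ as $(f(\alpha_i))_{i\le n}$. If the error values are random, then almost $n-k$ errors still determine $f$ with high probability [RU10]. We study whether $f$ can be found efficiently.

We use the semi-adversarial model of [BCDZ26], extended to non-uniform noise.

**Definition.** A random word $y\in\mathbb F^n$ is a *$(t,e,\rho)$-corruption* of $f$ if there is a fixed set $J$ of $e$ positions such that:

- the symbols $y_i$ with $i\notin J$ are fixed, and at most $t$ of them differ from $f(\alpha_i)$;
- the symbols $y_i$ with $i\in J$ are independent, and $\Pr[y_i=a]\le\rho$ for all $a\in\mathbb F$.

Uniform nonzero error values give $\rho=1/(q-1)$.

### 1.1 Previous results

**Up to the Johnson radius.** Guruswami and Sudan [GS99] list decode every RS code up to radius $n-\sqrt{n(k-1)}$. At a fixed relative distance below this radius, quasi-linear time suffices [Ale05].

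Power decoding [SSB10] is an alternative for random errors that needs no root-finding. Rosenkilde [Ros18] added a multiplicity $s$ to its powering parameter $\ell$, and obtained a heuristic radius that approaches the Johnson radius. Beyond half the minimum distance, its failure probability had been bounded only for $(s,\ell)=(1,2),(1,3),(2,3)$ [SSB10, Nie14, Ros18].

**Evaluation points in a subfield.** Suppose $\mathbb F$ has degree $d$ over a subfield containing the $\alpha_i$. Then $\frac d{d+1}(n-k)$ random errors can be corrected [BKY03]; see also [CS03]. Brakensiek, Chen, Dhar and Zhang [BCDZ26] extended this to semi-adversarial errors in quasi-linear time. Coming within $\varepsilon n$ of capacity in this way requires $q\ge n^{\Omega(1/\varepsilon)}$.

**Large characteristic.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ26] recently introduced *hidden derivatives* and used them to list decode RS codes up to capacity; see also [Jer26]. In the formulation of [HKS26], the algorithm requires characteristic greater than $k$. It takes time $q^{C}$, where $C$ depends on the rate and on the gap to capacity.

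**Limits of list decoding.** In fixed characteristic, at certain constant rates, full-length RS codes have lists of size $n^{\Omega(\log n)}$ at only $o(n)$ beyond the Johnson radius [AGG26, Zhu26]. As reported in [AGG26], Dao, Kominers, Thaler and Zheng obtained such a bound independently. Even over prime fields, lists of any prescribed polynomial size occur at a constant gap from capacity [AGG26]. So worst-case list decoding up to capacity cannot be polynomial-time over all fields, and cannot be quasi-linear over all prime fields.

### 1.2 New results

**Theorem 1.** *For every $\varepsilon\in(0,1)$ there are constants $C,c,n_0>0$ and a deterministic algorithm with the following property. Given any RS code of length $n\ge n_0$ over any finite field, and a word $y$, it performs $O_\varepsilon(n\log^{O(1)}n)$ field operations. If $y$ is a $(t,e,\rho)$-corruption of a message $f$ and*
$$2t+e\le n-k-\varepsilon n,$$
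*then it outputs $f$, except with probability at most $(C\rho)^{cn}$.*

The algorithm is not told $t$, $e$, $\rho$ or $J$. The classical condition for correcting $t$ errors and $e$ *erasures* is $2t+e\le n-k$. So Theorem 1 says that a random error costs asymptotically no more than an erasure. We note three consequences.

- **Capacity.** For uniform error values the failure probability is $q^{-\Omega_\varepsilon(n)}$, since $q\ge n$. Conditioning on the error positions shows that every family of RS codes of fixed rate below $1-p$ is decodable in quasi-linear time on the $q$-ary symmetric channel with error probability $p$.
- **Little randomness suffices.** If each random error has a constant number $\log_2(2C)$ of bits of min-entropy, the failure probability is already $2^{-cn}$.
- **Optimality.** Suppose $2t+e>n-k$, and take two codewords at distance $n-k+1$. Make up to $e$ of their differing positions uniform, and split the others evenly between the two. The result is a corruption of both codewords, so no decoder is reliable (compare [BCDZ26]).

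To our knowledge, no polynomial-time algorithm was known to correct $\Omega(n)$ random errors beyond the Johnson radius for constant-rate, full-length RS codes over binary fields. To our knowledge, quasi-linear time up to capacity is new even over prime fields.

Our second result concerns the unmodified decoder of [Ros18, Algorithm 1]. Its conjectured radius is
$$\tau_{\rm Pow}(s,\ell)=\frac{2\ell-s+1}{2(\ell+1)}\,n-\frac{\ell}{2s}(k-1)-\frac{\ell}{s(\ell+1)}.$$

**Theorem 2.** *Let $1\le s\le\ell$ and $\nu\ge1$ be integers. In any RS code, suppose $e$ errors occur at fixed positions, with independent uniform nonzero values, and*
$$e\le\tau_{\rm Pow}(s,\ell)-2s\ell(\ell+2)\nu .$$
*Then Power decoding returns the sent codeword, except with probability at most*
$$\binom e\nu\left(\frac{3s\ell(\ell+1)^2}{q-1}\right)^{\nu}\le\frac{\big(3s\ell(\ell+1)^2\big)^\nu}{\nu!}.$$

For fixed $(s,\ell)$, the failure probability therefore tends to zero as soon as $\tau_{\rm Pow}-e\to\infty$, uniformly over codes and fields.

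**Limitations.** The constants in Theorem 1 grow very quickly as $\varepsilon\to0$, and we make no claim of practicality. The $t$ adversarial errors may not depend on the random values. Theorem 2 does not cover the last $O_{s,\ell}(1)$ errors, and it does not give the sharper decay rate conjectured in [PR17].

### 1.3 Idea of the proof

Hidden-derivative interpolation works in every characteristic. What fails in small characteristic is solving the resulting differential equation. We never solve it.

Instead we compute a reduced basis of the module of *all* interpolation polynomials. A nearby codeword forces a large gap in the degrees of this basis. Let $F$ be the span, over the field of rational functions, of the basis vectors below the gap.

Changing one received symbol moves each degree by at most a constant, so it cannot change $F$ at all. It follows that $F$ essentially does not depend on the random error values. On the other hand, $F$ must change if *all* symbols are made generic. Hence a constant fraction of the symbols are in special position with respect to $F$. A local rank test finds these symbols, and almost none of them are random errors. We absorb them into a Welch–Berlekamp key equation and repeat a bounded number of times.

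The interpolation in Section 4 adapts the hidden derivatives and weight-restricted monomials of [BCPZZ26] to rational functions. The passage from a key equation to rational interpolation in Section 5 follows an idea of Wu [Wu08]. In geometric terms, $F$ is a step of a Harder–Narasimhan filtration, and varying the interpolation points is loosely analogous to the method of [EKL95]. The proofs use no outside results except standard facts and algorithms for polynomials and polynomial matrices.

## 2. Rigidity of interpolation modules

Write $T_i=X-\alpha_i$, $[L]=\{1,\dots,L\}$ and $x_+=\max(x,0)$. Let $\Omega=\overline{\mathbb F}(z_1,\dots,z_n)$, where the $z_i$ are indeterminates.

### 2.1 Reduced bases

Let $K$ be a field, and assign an integer *shift* to each coordinate of $K[X]^N$. The degree of a vector $Q$ is $\max_j(\deg Q_j+\text{shift}_j)$.

Every submodule $P$ has a *reduced basis* $b_1,\dots,b_r$ (see [MS03]). This means that $\deg\sum_j a_jb_j=\max_j(\deg a_j+\deg b_j)$ for all $a_j\in K[X]$. Order the degrees $d_j=\deg b_j$ increasingly and put $\Delta(P)=\sum_j d_j$. The space $P_{\le D}$ of vectors of degree at most $D$ satisfies
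$$\dim_KP_{\le D}=\sum_{j}(D+1-d_j)_+ .\tag{1}$$
Taking $D$ large shows that if $P'\subseteq P$ has the same rank as $P$, then
$$\Delta(P')=\Delta(P)+\dim_K P/P'.\tag{2}$$

### 2.2 Interpolation systems

An *interpolation system* consists of:

- a set $I\subseteq[n]$ and positive integers $N,m,\ell$;
- shifts on $M=\Omega[X]^N$;
- for each $i\in I$, an $N\times N$ matrix $\mathbf A_i(\zeta)$ over $\mathbb F[X,\zeta]$, of degree at most $\ell$ in $\zeta$.

For a symbol $a\in\Omega$ and a word $w\in\Omega^I$, put
$$M_i(a)=\{Q\in M: Q\mathbf A_i(a)\equiv0\bmod T_i^m\},\qquad E(w)=\bigcap_{i\in I}M_i(w_i).$$
Since $T_i^mM\subseteq M_i(a)$, the module $E(w)$ has rank $N$. Its reduced degrees $d_1(w)\le\dots\le d_N(w)$ form the *profile* of $w$. Define
$$H_w(D)=\dim_\Omega E(w)_{\le D},\qquad F_D(w)=\operatorname{span}_{\Omega(X)}E(w)_{\le D}.$$
The space $F_D(w)$ is spanned by the reduced basis vectors of degree at most $D$. If $w\in\mathbb F^I$, all these objects arise by scalar extension from $\mathbb F$, and algorithms compute them over $\mathbb F$.

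We will use the following fact, which follows by looking at a largest nonzero minor.

> **(R)** Let a matrix over $K[\zeta]$ have at most $mN$ columns and entries of degree at most $\ell$. Its rank at $\zeta=a$ is at most its rank over $K(\zeta)$. Equality holds for all but at most $\ell mN$ values of $a$, and for every $a$ transcendental over $K$.

For a subspace $F\subseteq\Omega(X)^N$, let
$$c_i(F,a)=\dim_\Omega\,(M\cap F)/(M_i(a)\cap F).$$
This is the rank of the map $(M\cap F)/T_i^m(M\cap F)\to M/T_i^mM$ induced by $\mathbf A_i(a)$. In particular, $0\le c_i(F,a)\le mN$.

Call $a$ *special for $(F,i)$* if $c_i(F,a)<\max_{a'\in\Omega}c_i(F,a')$. By (R), there are at most $\ell mN$ special values.

By (2) and the Chinese remainder theorem,
$$\Delta(E(w)\cap F)=\Delta(M\cap F)+\sum_{i\in I}c_i(F,w_i).\tag{3}$$
By (1),
$$H_w(D)\ \ge\ \dim (E(w)\cap F)_{\le D}\ \ge\ (D+1)\dim F-\Delta(E(w)\cap F).\tag{4}$$
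Both inequalities in (4) are equalities when $F=F_D(w)$. Indeed, the reduced basis vectors of degree at most $D$ then form a reduced basis of $E(w)\cap F$.

### 2.3 Rigidity

A *path* is a sequence of words in which consecutive words differ in at most one position.

**Lemma 3.** *In one step of a path, each $d_j$ changes by at most $m$. If no profile along a path meets the interval $(D,D+m]$, then $F_D$ is constant along the path.*

*Proof.* Suppose $w$ and $w'$ differ only at $i$. Then $T_i^mE(w)\subseteq E(w')$, so $F_D(w)\subseteq F_{D+m}(w')$ for every $D$. The same holds with $w$ and $w'$ exchanged. Comparing dimensions gives the first claim. Under the hypothesis of the second claim, $F_{D+m}=F_D$ for both words, so the two inclusions give equality. ∎

For $J\subseteq I$, call $w$ *generic on $J$* if $w_i=z_i$ for $i\in J$ and $w_i\in\mathbb F$ otherwise.

**Lemma 4.** *Let $w$ be generic on $J$, and suppose its profile misses $(D,D+m]$. Obtain $w'$ by replacing $z_i$ with $\lambda_iz_i+a_i$ for each $i\in J$, where $\lambda_i,a_i\in\overline{\mathbb F}$ and $\lambda_i\neq0$. Then $F_D(w')=F_D(w)$.*

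*Proof.* Make the replacements one at a time. Each intermediate word is the image of $w$ under a field automorphism of $\Omega$ fixing $\overline{\mathbb F}$, so it has the same profile as $w$. Apply Lemma 3. ∎

Call a random word $y\in\mathbb F^I$ *$\rho$-random on $J$* if it is fixed outside $J$, and its symbols in $J$ are independent and take each value with probability at most $\rho$. Its *generic version* is the non-random word obtained by putting $z_i$ in each position $i\in J$.

**Lemma 5.** *Let $y$ be $\rho$-random on $J$, let $w$ be its generic version, and let $\nu\ge1$ be an integer. Except with probability at most $\binom{|J|}{\nu}(3\ell mN^2\rho)^\nu$, the following holds for every integer $D$. If the profile of $y$ or the profile of $w$ misses $(D,D+2m\nu]$, then*
$$F_{D+m\nu}(y)=F_{D+m\nu}(w).$$

*Proof.* Form a path from $w$ to $y$ by revealing the symbols in $J$ one at a time. Call a step *exceptional* if it changes the profile.

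Condition on the symbols revealed so far. Let $w'$ be the current word and $i$ the next position, and write $w'(a)$ for $w'$ with $a$ in position $i$. For each $D$, the space $E(w'(a))_{\le D}$ is the kernel of the map
$$\Big(\bigcap_{j\ne i}M_j(w'_j)\Big)_{\le D}\longrightarrow M/T_i^mM$$
given by $\mathbf A_i(a)$. The domain is defined over $K=\mathbb F(z_j:j\ne i)$, and $w'_i=z_i$ is transcendental over $K$. By (R), $H_{w'(a)}(D)=H_{w'}(D)$ for all but at most $\ell mN$ values of $a$.

By (1), the multiplicity of $D$ in a profile is $H(D)-2H(D-1)+H(D-2)$. So the profile is unchanged if $H$ is unchanged at the at most $3N$ integers $d_j(w')$, $d_j(w')-1$, $d_j(w')-2$. Each step is therefore exceptional with conditional probability at most $3\ell mN^2\rho$. By a union bound over sets of $\nu$ steps, fewer than $\nu$ steps are exceptional, except with the stated probability.

In that case, by Lemma 3, any two profiles on the path differ entrywise by at most $m(\nu-1)$. If one of them misses $(D,D+2m\nu]$, then all of them miss $(D+m\nu,D+m\nu+m]$. Apply Lemma 3 again. ∎

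## 3. Detecting symbols that are not random

Fix an interpolation system and an integer $g\ge1$.

> **Detector.** Given $y\in\mathbb F^I$, find the least $r<N$ with $d_{r+1}(y)>d_r(y)+g$. If there is none, output $B(y)=\emptyset$. Otherwise *select* $F=F_{d_r(y)}(y)$ and output
> $$B(y)=\{i\in I: y_i\text{ is special for }(F,i)\}.$$

The first proposition shows that the detector outputs few random positions.

**Proposition 6.** *If $y$ is $\rho$-random on $J$, $\nu\ge1$ is an integer, and $g\ge2m\nu$, then*
$$\Pr\big[\,|B(y)\cap J|\ge\nu\,\big]\le2^{n+1}(3\ell mN^2\rho)^\nu .$$

*Proof.* Let $w$ be the generic version of $y$. Outside the exceptional event of Lemma 5, a selected space satisfies
$$F=F_{d_r(y)+m\nu}(y)=F_{d_r(y)+m\nu}(w).$$
So $F$ is one of the at most $N$ nonzero spaces $F_D(w)$, and these spaces are not random.

For each fixed such space, the events "$y_i$ is special", $i\in J$, are independent and have probability at most $\ell mN\rho$. At least $\nu$ of them occur with probability at most $2^n(\ell mN\rho)^\nu$. Sum over the spaces and add the probability from Lemma 5. ∎

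The second proposition gives a criterion for the output to be large. Let $z=(z_i)_{i\in I}$ be the fully generic word, and put
$$F^{\rm gen}=F_{d_1(z)+mN}(z).$$

**Proposition 7.** *Let $y\in\mathbb F^I$ be arbitrary. If the detector selects a space $F$ that does not contain $F^{\rm gen}$, then $|B(y)|>\frac{g}{2mN}-\frac12$.*

*Proof.* Put $d=d_r(y)$ and $\beta=mN|B(y)|$. Suppose for a contradiction that $2\beta+mN\le g$.

For $i\notin B(y)$ we have $c_i(F,z_i)\le c_i(F,y_i)$. So (3) gives $\Delta(E(z)\cap F)\le\Delta(E(y)\cap F)+\beta$. For $d\le D\le d+g$ we have $F=F_D(y)$, and (4) yields
$$\dim(E(z)\cap F)_{\le D}\ \ge\ H_y(D)-\beta\ \ge\ H_z(D)-\beta.\tag{5}$$
The last inequality holds because specializing $z$ to $y$ cannot increase the rank of the linear conditions that define $E(z)_{\le D}$.

By (1), $H_y(d+\beta)\ge\beta+1$. The first inequality in (5) therefore shows that $d_1(z)\le d+\beta$. Since $F^{\rm gen}\not\subseteq F$, there is a vector $Q\in E(z)\setminus F$ with
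$$\deg Q\le d+\beta+mN\le d+g-\beta.$$
The $\beta+1$ vectors $Q,XQ,\dots,X^\beta Q$ lie in $E(z)_{\le d+g}$ and are $\Omega$-linearly independent modulo $F$. This contradicts (5) at $D=d+g$. ∎

## 4. An interpolation system for rational functions

We now construct a system for which the detector has large output whenever $u(\alpha_i)=y_iv(\alpha_i)$ holds at somewhat more than $\deg u+\deg v$ positions.

### 4.1 The monomials

Take variables $U_0,U_1,\dots$ and $V_0,V_1,\dots$, and give $U_j$ and $V_j$ *weight* $j$. Let $\mathcal M(h,W)$ be the set of monomials of degree exactly $2h$ and weight at most $W$. Given an integer $b$, call such a monomial *bad* if its degree in the $U$-variables is less than $h-2b$, or if its weight is at most $W-b$.

**Lemma 8.** *For every $\eta\in(0,1)$ there are integers $b,h\ge1$ and $W\ge0$ such that $3b\le\eta h$ and at most an $\eta$-fraction of $\mathcal M(h,W)$ is bad.*

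*Proof.* Choose an integer $a\ge3/\eta$. Put $\xi=\eta/2$ and $\theta=(1-\xi^{a-1})/(1-\xi^a)<1$. Choose $b\ge 1$ with $\theta^b\le\xi$. Set $h=ab$ and $x=\xi^{1/b}$.

Monomials of degree $j$ in the $U$-variables correspond to partitions with at most $j$ parts. So the sum of $x^{\rm weight}$ over them is $P_j=\prod_{i=1}^j(1-x^i)^{-1}$. Put $Z_j=P_jP_{2h-j}$ and $Z=\sum_{j=0}^{2h}Z_j$. For $j<h-b$,
$$\frac{Z_j}{Z_{j+1}}=\frac{1-x^{j+1}}{1-x^{2h-j}}\le\frac{1-x^{h-b}}{1-x^h}=\theta .$$
Hence $Z_j\le\theta^bZ_{j+b}$ for $j<h-2b$, and so $\sum_{j<h-2b}Z_j\le\xi Z$.

We have $\sum_{W\ge0}|\mathcal M(h,W)|\,x^W=Z/(1-x)$. Counting the two kinds of bad monomials separately gives
$$\sum_{W\ge0}\#\{\text{bad monomials in }\mathcal M(h,W)\}\,x^W\le\frac{\xi Z+x^bZ}{1-x}=\frac{\eta Z}{1-x}.$$
So some $W$ has the required property. ∎

Fix such $b,h,W$, and put
$$N=|\mathcal M(h,W)|,\qquad \ell=2h,\qquad m=h-3b\ge(1-\eta)h.$$
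These numbers depend only on $\eta$. Identify $M$ with the free $\Omega[X]$-module on $\mathcal M(h,W)$.

### 4.2 The system

The Hasse derivative $u^{(j)}$ is the coefficient of $T^j$ in $u(X+T)$. In every characteristic it satisfies $(uv)^{(j)}=\sum_{i\le j}u^{(j-i)}v^{(i)}$.

Let $Q[u,v]$ denote the result of substituting $U_j=u^{(j)}$ and $V_j=v^{(j)}$ in $Q$. This is $\Omega(X)$-linear in $Q$.

For a $2\times2$ matrix $L$ over $\Omega[X]$, let $Q\circ L$ be the result of the substitution
$$\begin{pmatrix}U_j\\V_j\end{pmatrix}\mapsto\sum_{i\le j}L^{(j-i)}\begin{pmatrix}U_i\\V_i\end{pmatrix}.$$
It preserves the degree in the variables and does not increase weight, so it maps $M$ to $M$. By the product rule, for a column vector $p$ of two polynomials,
$$(Q\circ L)[p]=Q[Lp],\qquad (Q\circ L)\circ L'=Q\circ(LL').$$

Let $\mathbf A_i(\zeta)$ be the matrix of the map $Q\mapsto Q\circ L_i(\zeta)$, where
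$$L_i(\zeta)=\begin{pmatrix}T_i&\zeta\\0&1\end{pmatrix}.$$
Explicitly, $U_j\mapsto T_iU_j+U_{j-1}+\zeta V_j$, with $U_{-1}=0$, and $V_j\mapsto V_j$.

Finally, choose any integer $\sigma\ge W$. Give each monomial the shift $-\sigma$ times its degree in the $V$-variables. This defines an interpolation system for every $I\subseteq[n]$.

For $v\ne0$ put
$$\kappa(u,v)=2\max(\deg u,\ \deg v+\sigma)-\sigma .$$
This equals $\deg u+\deg v$ when $\deg u=\deg v+\sigma$.

**Lemma 9.**

1. *Every word $w$ satisfies $d_1(w)+h\sigma\le\eta hn$.*
2. *Let $Q\in E(w)$ and $v\neq0$. Suppose $u(\alpha_i)=w_iv(\alpha_i)$ at $A$ positions of $I$. If $mA>\deg Q+h\sigma+h\kappa(u,v)$, then $Q[u,v]=0$.*
3. *Let $u,v\in\mathbb F[X]$ with $v\ne0$. There are $Q\in F^{\rm gen}$ and a nonzero $\varphi\in\overline{\mathbb F}[X]$ of degree at most $W$ such that $Q[\varphi u,\varphi v]\ne0$.*

*Proof.* For a polynomial $\psi$, write $\Theta_\psi=\begin{pmatrix}1&\psi\\0&1\end{pmatrix}$. The map $Q\mapsto Q\circ\Theta_\psi$ is an automorphism of $M$.

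*Part 1.* We claim that $\dim M/M_i(a)\le\eta mN$. Since $L_i(a)=\Theta_aL_i(0)$, we may assume $a=0$.

Expand a monomial of $U$-degree $j$ under $U_r\mapsto T_iU_r+U_{r-1}$. If $j<h-2b$, every resulting monomial is bad. If $j\ge h-2b$, consider a term of the expansion that is not divisible by $T_i^m$. It takes the summand $U_{r-1}$ from more than $j-m\ge b$ factors. So its weight is less than $W-b$, and it is again bad.

Thus the image of $M$ in $M/T_i^mM$ lies in the submodule generated by the bad monomials. That submodule has dimension at most $\eta mN$, which proves the claim.

By the symmetry between $U$ and $V$, the average $V$-degree of a monomial is $h$. Hence $\Delta(M)=-h\sigma N$. Equation (3), applied to the whole space, gives $Nd_1(w)\le-h\sigma N+\eta mNn$.

*Part 2.* At a matching position, $(u,v)^{\mathsf T}=L_i(w_i)p$ for a polynomial vector $p$. So $T_i^m$ divides $(Q\circ L_i(w_i))[p]=Q[u,v]$. On the other hand, the choice of shifts gives
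$$\deg Q[u,v]\le\deg Q+2h\max(\deg u,\deg v+\sigma)=\deg Q+h\sigma+h\kappa(u,v)<mA.$$
Therefore $Q[u,v]=0$.

*Part 3.* Consider the $N$ intervals $(d_1(z)+jm,\ d_1(z)+(j+1)m]$ for $0\le j<N$. One of them, say $(D,D+m]$, misses the profile of $z$. Put $F'=F_D(z)$. Then $0\ne F'\subseteq F^{\rm gen}$.

We first show that $F'\circ\Theta_\psi\subseteq F'$ for every $\psi\in\overline{\mathbb F}[X]$ of degree at most $W$. Put $z'_i=z_i+\psi(\alpha_i)$. The identity
$$\Theta_\psi L_i(z_i)=L_i(z'_i)\,\Theta_{(\psi-\psi(\alpha_i))/T_i}$$
shows that $E(z')\circ\Theta_\psi\subseteq E(z)$. This substitution does not increase the shifted degree. Indeed, each replacement of a $U$-variable by a $V$-variable introduces a coefficient of degree at most $W$ and lowers the shift by $\sigma\ge W$. Hence $F_D(z')\circ\Theta_\psi\subseteq F'$. By Lemma 4, $F_D(z')=F'$, as required.

Now take a nonzero $Q_0\in F'\cap M$. Choose $x_0\in\overline{\mathbb F}$ with $v(x_0)\ne0$ and $Q_0|_{X=x_0}\ne0$. Since $\overline{\mathbb F}$ is infinite, there is a point $(u_0,\dots,u_W,v_0,\dots,v_W)$ over $\overline{\mathbb F}$, with $v_0\ne0$, at which $Q_0|_{X=x_0}$ does not vanish.

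The polynomial $v$ is a unit modulo $(X-x_0)^{W+1}$. So we can choose $\varphi$ of degree at most $W$ such that the Taylor expansion of $\varphi v$ at $x_0$ begins with the coefficients $v_0,\dots,v_W$. Then $\varphi v$ is also a unit. So we can choose $\psi$ of degree at most $W$ such that the expansion of $\varphi u+\psi\varphi v$ begins with $u_0,\dots,u_W$.

The vector $Q=Q_0\circ\Theta_\psi$ lies in $F'$, and $Q[\varphi u,\varphi v]=Q_0[\varphi u+\psi\varphi v,\varphi v]$ is nonzero at $x_0$. ∎

### 4.3 The detector makes progress

From now on, run the detector on this system with $g=\lfloor\eta n/N\rfloor$. Put $\delta=\eta/(4mN^2)$.

**Proposition 10.** *Let $n$ be sufficiently large in terms of $\eta$. Let $y\in\mathbb F^I$ and $u,v\in\mathbb F[X]$ with $v\ne0$. If $u(\alpha_i)=y_iv(\alpha_i)$ at $A\ge\kappa(u,v)+4\eta n$ positions of $I$, then $|B(y)|\ge\delta n$.*

*Proof.* Let $Q\in E(y)$ have degree at most $d_1(y)+Ng$, and let $\varphi\ne0$ have degree at most $W$. By Lemma 9(1), $\deg Q+h\sigma\le2\eta hn$. Also $\kappa(\varphi u,\varphi v)\le\kappa(u,v)+2W$. Since $A\le n$, once $\eta n>2W$ we have
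$$mA\ge hA-\eta hn\ge h\kappa(u,v)+3\eta hn>\deg Q+h\sigma+h\kappa(\varphi u,\varphi v).$$
Lemma 9(2) gives $Q[\varphi u,\varphi v]=0$. By linearity, this holds for every $Q$ in $F^*=F_{d_1(y)+Ng}(y)$.

By Lemma 9(3), $F^*$ does not contain $F^{\rm gen}$. In particular $F^*$ is not the whole space, so $d_N(y)>d_1(y)+Ng$ and the detector finds a gap. Because it takes the first gap, the selected space $F$ lies in $F^*$. So $F$ does not contain $F^{\rm gen}$ either. Proposition 7 now gives $|B(y)|>g/(2mN)-1/2$, which is at least $\delta n$ for large $n$. ∎

## 5. The decoder: proof of Theorem 1

Use the constants of Section 4 with $\eta=\varepsilon/8$. Assume throughout that $n$ is sufficiently large in terms of $\varepsilon$.

For $S\subseteq[n]$, consider the Welch–Berlekamp module
$$\mathcal L_S=\{(\Lambda,\Psi)\in\mathbb F[X]^2:\ \Psi(\alpha_i)=y_i\Lambda(\alpha_i)\text{ for all }i\in S\},$$
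with degree $\max(\deg\Lambda+k-1,\ \deg\Psi)$. It has the basis $(1,R_S),(0,G_S)$, where $R_S$ interpolates $y$ on $S$ and $G_S=\prod_{i\in S}T_i$.

Let $(\Lambda_1,\Psi_1),(\Lambda_2,\Psi_2)$ be a reduced basis, with degrees $0\le D_1\le D_2$. By (2), and by comparing determinants,
$$D_1+D_2=k-1+|S|,\qquad \Lambda_1\Psi_2-\Lambda_2\Psi_1\in\mathbb F^\times G_S.\tag{6}$$

> **Decoder.** Start with $S=\emptyset$ and repeat the following round.
>
> 1. Compute a reduced basis of $\mathcal L_S$ as above.
> 2. For $i\notin S$ and $j=1,2$, put $a_{ji}=\Psi_j(\alpha_i)-y_i\Lambda_j(\alpha_i)$. Let $Z=\{i\notin S:a_{1i}=0\}$ and $I=[n]\setminus(S\cup Z)$. For $i\in I$, put $y'_i=-a_{2i}/a_{1i}$.
> 3. Run the detector on $y'\in\mathbb F^I$ with $\sigma=D_2-D_1+W$. Let $B$ be its output.
> 4. If $|Z\cup B|\ge\delta n$, replace $S$ by $S\cup Z\cup B$. Otherwise stop: output $\Psi_1/\Lambda_1$ if it is a polynomial of degree less than $k$, and report failure if it is not.

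The set $S$ is enlarged at most $1/\delta$ times.

### 5.1 Few random positions enter $S$

Put $\nu=\lfloor\eta\delta n\rfloor$. Then $\nu\ge1$ and $2m\nu\le g$. We may assume $\rho\le1/2$, since otherwise the theorem is trivial for $C\ge2$.

Fix any set $S\subseteq[n]$, whether or not the decoder reaches it. Consider the sets $Z$ and $B$ that a round starting from $S$ would compute. Condition on $(y_i)_{i\in S}$. This fixes the reduced basis and $\sigma$.

For $i\notin S$, the determinant in (6) is nonzero at $\alpha_i$. So $a_{1i}=0$ for at most one value of $y_i$, and the map $y_i\mapsto y'_i$ is injective on the other values. In particular,
$$\Pr[\,|Z\cap J|\ge\nu\,]\le2^n\rho^\nu.$$

Now condition also on $Z$. This imposes a separate condition on each coordinate, so independence is preserved. For $i\in I$ it excludes at most one value of $y_i$. Hence $y'$ is $2\rho$-random on $J\cap I$, and Proposition 6 gives
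$$\Pr[\,|B\cap J|\ge\nu\,]\le2^{n+1}(6\ell mN^2\rho)^\nu .$$

Take a union bound over all $2^n$ sets $S$. Except with probability at most $12^n(6\ell mN^2\rho)^\nu$, every $S$ satisfies $|(Z\cup B)\cap J|<2\nu$. In that event, throughout the run,
$$|S\cap J|\le2\nu/\delta\le\varepsilon n/4.\tag{7}$$

Put $c=\eta\delta/2$ and $C=6\ell mN^2\cdot12^{1/c}$. Since $\nu\ge cn$, the exceptional probability is at most $\min\{1,(C\rho)^\nu\}\le(C\rho)^{cn}$.

### 5.2 Correctness

Assume (7), and consider the last round. In this round $|Z|<\delta n$ and $|B|<\delta n$.

Let $\Lambda$ be the product of the $T_i$ over those $i\in S$ with $y_i\ne f(\alpha_i)$. By (7), its degree $t_S$ is at most $t+\varepsilon n/4$. The vector $(\Lambda,\Lambda f)$ lies in $\mathcal L_S$ and has degree $t_S+k-1$. So
$$(\Lambda,\Lambda f)=u\,(\Lambda_1,\Psi_1)+v\,(\Lambda_2,\Psi_2),$$
where $\deg u\le t_S+k-1-D_1$ and $\deg v\le t_S+k-1-D_2$.

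If $v=0$, then $\Psi_1/\Lambda_1=f$ and the output is correct.

Suppose $v\ne0$. The degree bounds and (6) give
$$\kappa(u,v)\le2(t_S+k-1-D_1+W)-\sigma=2t_S+k-1-|S|+W.$$
At every $i\in I$ with $y_i=f(\alpha_i)$ we have
$$u(\alpha_i)a_{1i}+v(\alpha_i)a_{2i}=\Lambda(\alpha_i)\big(f(\alpha_i)-y_i\big)=0,$$
that is, $u(\alpha_i)=y'_iv(\alpha_i)$. The number $A$ of such positions satisfies
$$A\ge(n-t-e)-(|S|-t_S)-|Z|.$$
Therefore
$$A-\kappa(u,v)\ \ge\ n-k-t-e-t_S-W-\delta n\ \ge\ \varepsilon n-\frac{\varepsilon n}4-W-\delta n\ \ge\ \frac{\varepsilon n}{2}=4\eta n.$$
The last inequality uses $\delta\le\varepsilon/8$ and $W\le\varepsilon n/8$. By Proposition 10, $|B|\ge\delta n$, which is a contradiction. So $v=0$, and the decoder outputs $f$.

### 5.3 Running time

For polynomials of degree $O(n)$ and matrices of bounded dimensions, each of the following tasks can be done deterministically with $O(n\log^{O(1)}n)$ field operations:

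- multiplication, division, interpolation, and simultaneous reduction modulo polynomials of total degree $O(n)$ [GG13];
- computing a basis, of degree $O(n)$, of the kernel module of a polynomial matrix [ZLS12];
- computing a reduced basis of the row module of a nonsingular matrix [GSSV12].

Shifts of size $O(n)$ are handled by multiplying columns by powers of $X$. Our shifts have this size, because $\sigma\le2n+W$.

Steps 1, 2 and 4 consist of these tasks. For Step 3, let $G=\prod_{i\in I}T_i$ and let $R$ interpolate $y'$. For each $i\in I$,
$$\begin{pmatrix}G&R\\0&1\end{pmatrix}=L_i(y'_i)\begin{pmatrix}G/T_i&(R-y'_i)/T_i\\0&1\end{pmatrix}.$$
The last factor induces a linear change of the variables $U_j,V_j$ with determinant $(G/T_i)^{W+1}$. This change is invertible modulo $T_i^m$. Hence
$$E(y')=\{Q: Q\mathbf A\equiv0\bmod G^m\},$$
where $\mathbf A$ is the matrix of $Q\mapsto Q\circ\begin{pmatrix}G&R\\0&1\end{pmatrix}$.

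Stack $\mathbf A$ on top of $G^m\,\mathrm{Id}$, compute a basis of the left kernel, and keep the first $N$ coordinates. This gives a basis of $E(y')$. Row reduction then gives the profile and a matrix whose rows span $F$. The left kernel of a right kernel basis of that matrix is $M\cap F$.

Finally, reduce a basis of $M\cap F$ modulo every $T_i^m$. To decide whether $y'_i$ is special, compare the rank of a bounded-size, bounded-degree matrix over $\mathbb F(\zeta)$ with its rank at $\zeta=y'_i$. This costs $O_\varepsilon(1)$ operations per position.

There are $O_\varepsilon(1)$ rounds, so Theorem 1 follows. ∎

## 6. Power decoding: proof of Theorem 2

Let $G=\prod_{i=1}^nT_i$, and let $R$ of degree less than $n$ interpolate the received word $y$. Let $J$ be the set of error positions. Put $\Lambda=\prod_{i\in J}T_i$ and $A=n-e$.

We recall what we need about the decoder from [Ros18, Section 3]. It solves a system of key equations in polynomials $\lambda_1,\dots,\lambda_s,\psi_1,\dots,\psi_\ell$, with $\lambda_1$ monic of least possible degree. With $\psi_0=\lambda_1$, every solution satisfies, for $0\le j\le\ell$,
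$$\psi_j\equiv\sum_{i=0}^{\min(j,s-1)}\lambda_{i+1}\binom jiR^{j-i}G^i\pmod{G^s},\qquad \deg\psi_j\le\deg\lambda_1+j(k-1).\tag{8}$$
There is a solution with $\lambda_1=\Lambda^s$, so the one found has $\deg\lambda_1\le se$. The decoder returns the sent codeword if $\lambda_1=\Lambda^s$ and $\psi_1=\lambda_1f$.

We analyze it through the Guruswami–Sudan interpolation system. Here $I=[n]$, $N=\ell+1$ and $m=s$. The module $M$ consists of the polynomials $Q(Y)\in\Omega[X][Y]$ of $Y$-degree at most $\ell$, and $Y^j$ has shift $j(k-1)$. The matrix $\mathbf A_i(\zeta)$ represents $Q(Y)\mapsto Q(\zeta+T_iY)$. Thus $M_i(a)$ consists of the polynomials that vanish to order $s$ at $(\alpha_i,a)$.

**Lemma 11.** *If $(Y-f)^j\in F_{sA-1}(y)$ for $1\le j\le s$, then Power decoding succeeds.*

*Proof.* Given the solution found by the decoder, define an $\Omega(X)$-linear functional $\pi$ by $\pi(Y^j)=\psi_j$.

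For $Q\in E(y)$, every coefficient of $Q(R+GY)$ is divisible by $G^s$. So (8) gives
$$\pi(Q)\equiv\sum_{i<s}\lambda_{i+1}\cdot[Y^i]\,Q(R+GY)\equiv0\pmod{G^s}.$$
Also $\deg\pi(Q)\le se+\deg Q$, which is less than $sn$ when $\deg Q<sA$. Hence $\pi$ vanishes on $F_{sA-1}(y)$.

From $\pi(Y-f)=0$ we get $\psi_1=\lambda_1f$. Next, $(Y-R)^s\in E(y)$. Expanding this polynomial in powers of $Y-f$ shows that $G^s$ divides $\pi((Y-R)^s)=\lambda_1(f-R)^s$. Since $f-R$ is nonzero at the error positions, $\Lambda^s$ divides $\lambda_1$. So $\lambda_1=\Lambda^s$. ∎

The next lemma handles the vanishing of binomial coefficients in small characteristic. For a function $\gamma$ and a set $K$, write $\gamma(K)=\sum_{j\in K}\gamma(j)$.

**Lemma 12.** *Let $1\le s\le L$ and $K\subseteq[L]$. Let $\mu_a$ be the least number of elements of $K$ in an interval of $a$ consecutive integers in $[L]$. Let $\gamma:[L]\to\mathbb R_{\ge0}$ be such that $\gamma(j)/\min(j,s)$ is non-increasing on $[L]$ and constant on $[s]$. Then*
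$$\gamma([L])\sum_{a=1}^s\mu_a\le\binom{s+1}2\gamma(K).$$

*Proof.* Put $\bar\mu_b=(\mu_1+\dots+\mu_b)/\binom{b+1}2$ and $\bar\mu_0=0$. For $a\le b<L$, splitting an interval shows that $\mu_a+\mu_{b+1-a}\le\mu_{b+1}$. Summing over $a\in[b]$ gives $\bar\mu_b\le\mu_{b+1}/(b+1)$. Since $\bar\mu_{b+1}$ is a weighted average of these two numbers, the sequence $\bar\mu_b$ is non-decreasing.

For $s\le b\le L$, let $\omega_b(j)=\min(j,s)$ if $j\le b$, and $\omega_b(j)=0$ otherwise. This function is the sum of the indicators of the intervals $\{i,\dots,b\}$ for $i\in[s]$. So
$$\omega_b(K)\ge\sum_{a=b-s+1}^b\mu_a=\bar\mu_b\binom{b+1}2-\bar\mu_{b-s}\binom{b-s+1}2\ge\bar\mu_b\,\omega_b([L])\ge\bar\mu_s\,\omega_b([L]).$$
By hypothesis, $\gamma$ is a nonnegative linear combination of the $\omega_b$. Hence $\gamma(K)\ge\bar\mu_s\gamma([L])$. ∎

**Proof of Theorem 2.** We verify the hypothesis of Lemma 11. The substitution $Y\mapsto Y+f$ preserves degrees and carries $E(y)$ onto the module of the error vector. So we may assume $f=0$. Let $w$ be the generic version of $y$. It has $z_i$ in the positions of $J$ and $0$ elsewhere.

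*Step 1: reduction to a set of monomials.* The profile of $w$ has $\ell+1$ entries. Consider $\ell+2$ consecutive intervals of length $2s\nu$, the last ending at $sA-1$. One of them, say $(D,D+2s\nu]$, misses the profile. Put $\theta=sA-1-D$, so that
$$0<\theta\le2s(\ell+2)\nu.$$
Let $F=F_D(w)$. By Lemma 5 with $\rho=1/(q-1)$, except with the probability stated in the theorem,
$$F=F_{D+s\nu}(w)=F_{D+s\nu}(y)\subseteq F_{sA-1}(y).$$
It remains to prove the deterministic statement that $Y,\dots,Y^s\in F$.

Choose $\lambda\in\overline{\mathbb F}^\times$ such that $1,\lambda,\dots,\lambda^\ell$ are distinct. The substitution $Y\mapsto\lambda Y$ maps $F_D(\lambda w)$ onto $F_D(w)$. By Lemma 4, these two spaces are equal. So $F$ is invariant under a diagonal operator with distinct eigenvalues. Therefore $F=F_{P^*}$ for some $P^*\subseteq\{0,\dots,\ell\}$, where $F_P$ denotes the span of $\{Y^j:j\in P\}$.

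*Step 2: an optimization problem.* By (4) and its equality case, $P^*$ maximizes
$$\Phi(P)=(D+1)|P|-\Delta(E(w)\cap F_P).$$

We compute $\Phi$ from (3). Let $\operatorname{rk}_a(P)$ be the rank over $\mathbb F$ of the matrix $\big(\binom ji\big)_{j\in P,\,0\le i<a}$. Vanishing to order $s$ at $(\alpha_i,w_i)$ means that, for each $a\in[s]$, the coefficient of $T_i^{s-a}$ vanishes to order $a$ at $Y=w_i$. Hence
$$c_i(F_P,0)=\sum_{j\in P}(s-j)_+,\qquad c_i(F_P,z_i)=\sum_{a=1}^s\operatorname{rk}_a(P).$$
In the second formula we have rescaled rows and columns by powers of $z_i$. Also $\Delta(M\cap F_P)=\sum_{j\in P}j(k-1)$. With $\gamma(j)=A\min(j,s)-j(k-1)$, we obtain
$$\Phi(P)=\sum_{j\in P}(\gamma(j)-\theta)-e\sum_{a=1}^s\operatorname{rk}_a(P).$$

Put $x=\tau_{\rm Pow}(s,\ell)+\frac{\ell}{s(\ell+1)}-e$. The hypothesis on $e$ gives $x>\ell\theta$. Direct summation gives
$$\gamma([\ell])=e\binom{s+1}2+s(\ell+1)x>0.\tag{9}$$
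Since $\gamma(j)\le j\gamma(1)$, it follows that $\gamma(1)>0$. Moreover, $\gamma(j)=j\gamma(1)$ for $j\le s$, and $\gamma$ is non-increasing for $j\ge s$.

Let $L$ be the largest $j\le\ell$ with $\gamma(j)\ge0$, and put $\Gamma=\gamma([L])$. Then
$$L\ge s,\qquad \gamma([\ell])\le\Gamma\le\ell s\,\gamma(1).\tag{10}$$
Deleting an index $j$ with $\gamma(j)\le0$ from a set strictly increases $\Phi$. So $P^*\subseteq[L]$.

*Step 3: the maximizer contains $[s]$.* Let $K=[L]\setminus P^*$, and define $\mu_a$ as in Lemma 12.

Any $a$ consecutive rows of $\big(\binom ji\big)_{0\le i<a}$ are linearly independent over every field. This is because a nonzero polynomial $Y^{j_0}p(Y)$ with $\deg p<a$ cannot vanish to order $a$ at $Y=1$. Hence $\operatorname{rk}_a([L])=a$ and $\operatorname{rk}_a(P^*)\ge a-\mu_a$.

Using Lemma 12, and then (9) and (10), we get
$$
\begin{aligned}
0\ \ge\ \Phi([L])-\Phi(P^*)&\ \ge\ \gamma(K)-\ell\theta-e\sum_{a=1}^s\mu_a\\
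&\ \ge\ \frac{\gamma(K)}{\Gamma}\left(\Gamma-e\binom{s+1}2\right)-\ell\theta\ \ge\ \frac{\gamma(K)}{\gamma(1)}\,x-\ell\theta .
\end{aligned}
$$
Since $x>\ell\theta$, this forces $\gamma(K)<\gamma(1)$. So $K$ contains no element of $[s]$, and $Y,\dots,Y^s\in F$.

Finally, the second inequality in the theorem follows from $e\le q-1$. ∎
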